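\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\newtheorem{propABC}[thmABC]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{recollection}[equation]{Recollection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\dv}{div}
\newcommand{\et}{\text{\rm\'et}}
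\newcommand{\awn}{\mathrm{awn}}
\newcommand{\pin}{\mathrm{pin}}
\newcommand{\che}{\mathrm{chi}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\dO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ph}{\varphi}

\begin{document}

\title[\'Etale reconstruction over local fields]{The \'etale topos reconstructs varieties over local fields of any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field with a discrete valuation of residue characteristic $p>0$, assumed uncountable if it has characteristic $p$. We prove that, once universal homeomorphisms are inverted, morphisms between $K$-schemes of finite type are the same as pinned morphisms between their \'etale topoi. This extends the theorem of Carlson and Stix for sub-$p$-adic fields, notably to $\bF_q((t))$. A complete discretely valued field has this property exactly when its residue characteristic is positive. We also obtain a relative version that needs no openness hypothesis. The proof replaces Mochizuki's $\Hom$-theorem by a bound on the Swan conductors of pulled-back Artin--Schreier classes and a differentiation argument on generalized Jacobians.
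\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\scriptsize\tableofcontents}

\section{Introduction}

One of the anabelian conjectures in Grothendieck's letter to Faltings \cite{Gro} predicts that the \'etale topos remembers a scheme of finite type over a finitely generated field, up to universal homeomorphism. Voevodsky \cite{Voe} settled the case of normal schemes in characteristic zero. Carlson--Haine--Wolf \cite{CHW} treated all schemes of finite type over infinite finitely generated fields, and Berens \cite{Ber} independently adapted Voevodsky's proof to positive characteristic. Carlson and Stix \cite{CS} then proved the statement over every sub-$p$-adic field, using Mochizuki's $\Hom$-theorem \cite{Moc}.

All these proofs require that an element of the base field be determined by its Kummer class. Over $\bF_q((t))$ this fails completely: every principal unit has trivial \'etale Kummer class. Mochizuki's theorem does not apply to such a field either. In this paper we prove reconstruction for a class of fields that contains all sub-$p$-adic fields and all local fields of positive characteristic.

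To formulate the result, call a geometric morphism \textbf{pinned} if it preserves closed points. Let $\mathbf{RTop}^{\pin}_K$ be the category of coherent topoi over $\Spec(K)_\et$ with pinned morphisms, and let $\mathrm{UH}$ be the class of universal homeomorphisms.

\begin{thmABC}\label{thm:A}
Let $K$ be a field that admits a discrete valuation of residue characteristic $p>0$. If $K$ has characteristic $p$, assume that $K$ is uncountable. Then the functor
\[
(-)_\et\colon \mathbf{Sch}^{\mathrm{ft}}_K[\mathrm{UH}^{-1}]\longrightarrow \mathbf{RTop}^{\pin}_K
\]
is fully faithful.
\end{thmABC}

Write $X^\awn$ for the absolute weak normalization of $X$. It is the seminormalization in characteristic zero and the perfection in characteristic $p$. By \cite{CHW}, the conclusion of Theorem~\ref{thm:A} means that
\begin{equation}\label{eq:main}
\Hom_K(X^\awn,Y)\longrightarrow \Hom_K^{\pin}(X_\et,Y_\et)
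\end{equation}
is bijective for all $X$ and $Y$ of finite type over $K$. We then say that $K$ \textbf{satisfies \'etale reconstruction}.

The valuation need not be complete, and its residue field is arbitrary. The valuation of $\bQ_p$ extends to a discrete valuation on every finitely generated extension, so Theorem~\ref{thm:A} contains \cite[Theorem~A]{CS}. In positive characteristic it covers $\kappa((t))$ for every field $\kappa$, all finitely generated extensions of such fields, and all their uncountable subfields on which the valuation is nontrivial. Among complete fields the range is optimal.

\begin{corABC}\label{cor:B}
A complete discretely valued field satisfies \'etale reconstruction if and only if its residue characteristic is positive. In particular, every non-archimedean local field satisfies \'etale reconstruction.
\end{corABC}

The essential case of Theorem~\ref{thm:A} is a pinned morphism $\psi$ from a curve $U$ to the affine line. It induces a function $\theta\colon U(\overline K)\to\overline K$, which we must prove to be algebraic. In characteristic $p$, the values of $\theta$ are recorded by the pullbacks of the Artin--Schreier classes $[f]$ of polynomials $f$. A priori these pullbacks can be arbitrarily wild at infinity. The main step excludes this.

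\begin{propABC}[see Lemma~\ref{lem:pigeon} and Propositions~\ref{prop:poles} and~\ref{prop:bounded}]\label{prop:C}
Let $K$ be an uncountable discretely valued field of characteristic $p$, and let $\psi\colon U_\et\to\bA^1_{K,\et}$ be a non-constant pinned morphism over $K$, with $U$ a smooth geometrically connected curve. After shrinking $U$ and making a fractional linear change of coordinate on the target, the Swan conductors of $\psi^*[f]$ are bounded in terms of $\deg f$, uniformly for $f\in\overline K[y]$.
\end{propABC}

It follows that $\theta$ and $\theta^{p+1}$ define abstract homomorphisms on the points of one generalized Jacobian. We differentiate these homomorphisms and recover $\theta^p$ as a quotient of algebraic differentials, up to a field automorphism. The Galois action then removes the automorphism. In characteristic zero the same argument applies to $\log\theta$ and $\log(\theta-1)$.

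Uncountability is used only in the proof of Proposition~\ref{prop:C}. We do not know whether it can be dropped, for instance for the henselization of $\bF_p(t)$. Over such a field we still prove that $\theta$ is algebraic if its fibres have bounded cardinality (Proposition~\ref{prop:curves}).

Our last result concerns general bases. Following \cite{CS}, a geometric morphism is \textbf{chivalrous} if images of constructible sets are constructible.

\begin{thmABC}\label{thm:D}
Let $S$ be an integral noetherian Nagata scheme whose function field satisfies \'etale reconstruction. Let $X$ and $Y$ be of finite type over $S$, and suppose that every irreducible component of $X$ dominates $S$. Then
\[
\Hom_S(X^\awn,Y)\longrightarrow\Hom_S^{\che}(X_\et,Y_\et)
\]
is bijective.
\end{thmABC}

A noetherian local domain that is not a field is dominated by a discrete valuation ring of its fraction field. So by Theorem~\ref{thm:A}, the hypothesis on the function field holds for every $S$ of mixed characteristic. It also holds for every positive-dimensional $S$ over $\bF_p$ with uncountable function field. In \cite[Theorem~D]{CS} the base is geometrically unibranch with sub-$p$-adic function fields, and the components of $X$ are universally open over it. The last condition excludes, for example, the blow-up of a regular surface $S$ in a point.

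Several ideas come from earlier work. Pulling back Kummer classes and measuring them with a discrete valuation goes back to \cite{Voe,CHW}. Homomorphisms of generalized Jacobians enter the problem in \cite{CS}, following Creutz and Voloch \cite{CV}. Recognizing a field automorphism through an interpretation of the field is the method of Zilber \cite{Zil} and Castle--Dan-Cohen--Hasson \cite{CDH}, who study isomorphisms of abstract Jacobians. Splitting radii of covers of degree $p$ were used in anabelian geometry by Lepage \cite{Lep}.

\subsection*{Notation and conventions}
Discrete valuations are nontrivial and of rank one. We write $k=\overline K$, and $y$ is the coordinate of $\bA^1$. In characteristic $p$ we put $\wp(a)=a^p-a$. The letter $\ell$ denotes a prime different from $p$. Results of \cite{CHW} are numbered as they are quoted in \cite{CS}.

\section{Preliminaries on topoi}

We collect the formal properties of pinned morphisms that we need. Here $K$ is any field, and $X$ and $Y$ are of finite type over $K$. Passing to the perfect closure of $K$ changes neither side of \eqref{eq:main}.

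\begin{recollection}\label{rec:points}
The groupoid $\Hom_K^\pin(X_\et,Y_\et)$ is equivalent to a set, and \eqref{eq:main} is injective \cite[Proposition~3.10, Theorem~4.8]{CHW}. Let $\ph\colon X_\et\to Y_\et$ be pinned over $K$. If $V\to Y$ is \'etale, separated and quasi-compact, then so is $\ph^*V\to X$, and $(\ph^*V)_\et\to V_\et$ is pinned \cite[\S2]{CS}. In particular, we may extend scalars to algebraic extensions of $K$.

For a perfect algebraic extension $L/K$ and $x\in X(L)$, the composite $\ph\circ x_\et$ comes from a unique point $\ph(x)\in Y(L)$ \cite[Proposition~4.5]{CHW}. We obtain a Galois equivariant map $X(k)\to Y(k)$ with Zariski closed fibres. For a finite Galois module $N$ and $a\in\rH^1(Y_L,N)$, functoriality gives
\begin{equation}\label{eq:values}
(\ph^*a)(x)=a(\ph(x))\qquad\text{in }\rH^1(L,N).
\end{equation}
\end{recollection}

\begin{recollection}\label{rec:reduction}
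Call a function $X(k)\to k$ \textbf{regular} if it comes from $\dO(X_k^\awn)$. A regular Galois equivariant function comes from $\dO(X^\awn)$. The presheaf $X\mapsto\dO(X^\awn)$ is a sheaf for the $h$-topology \cite[\S5]{CHW}, and its sections are determined by their values. Hence regularity can be tested after pullback along a proper surjection or an \'etale covering.

Suppose that for every affine \'etale $V\to Y$ and every $a\in\dO(V)$, the function $a\circ\ph$ on $(\ph^*V)(k)$ is regular. Then $\ph$ is induced by a morphism $g\colon X^\awn\to Y$, see \cite[Proposition~5.11]{CHW} and \cite{Voe}. Indeed, the hypothesis provides $g$ together with natural maps $\ph^*V\to g^*V$. These maps are \'etale and bijective on $k$-points, hence isomorphisms.
\end{recollection}

\section{Morphisms between \'etale topoi and generalized Jacobians}\label{sec:jac}

The aim of this section is to produce homomorphisms on a generalized Jacobian from a pinned morphism of a curve to the line.

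Let $K$ have a discrete valuation $v$ of residue characteristic $p$. Extend it to $v\colon k^\times\to\bQ$. Let $|\cdot|$ be a corresponding absolute value and $\hat k$ the completion. In \S\ref{sec:jac} and \S\ref{sec:rec}, the letter $L$ denotes the perfect closure of a finite extension of the henselization of $K$ in $k$. We enlarge $L$ when finitely many data need to be defined over it. The group $v(L^\times)$ is isomorphic to $\bZ$ in characteristic zero and to $\bZ[1/p]$ in characteristic $p$. In both cases it embeds into its $\ell$-adic completion.

Fix a smooth, affine, geometrically connected curve $U$ over $L$ with smooth compactification $X$. The points of $X\smallsetminus U$ are the \textbf{cusps}, and we take them to be $L$-rational. Fix a pinned morphism $\psi\colon U_\et\to\bA^1_{L,\et}$ over $L$ whose map on points
\[
\theta\colon U(k)\longrightarrow k
\]
is not constant. The fibres of $\theta$ are closed, hence finite. What we prove about $\theta$ applies equally to its composite with a non-constant polynomial, and to the maps induced on \'etale covers.

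\subsection{Kummer classes and discs}

A \textbf{disc} is an affinoid subdomain $D$ of $X_{\hat L}$, for some $L$, together with a function $u\in L(X)$ that maps it isomorphically onto a closed disc with centre in $L$ and radius in $|L^\times|$. Every point of $X(k)$ lies in arbitrarily small discs. We identify $D$ with its set of $k$-points. Since $L$ is henselian and perfect, $x\in D$ is $L$-rational if and only if $u(x)\in L$. We put
\[
\osc(\theta;D)=\sup\{|\theta(x)-\theta(x')| : x,x'\in D\cap U(k)\}.
\]

\begin{lemma}\label{lem:kummer}
Let $D$ be a disc and $b\in k$. Let $x_1,\dots,x_m$ be the points of $D$ that are cusps or lie in $\theta^{-1}(b)$. There are $C>0$ and $n_i\in\bQ$ such that all other $x\in D$ satisfy
\[
|\theta(x)-b|=C\prod_i|u(x)-u(x_i)|^{n_i}.
\]
\end{lemma}

\begin{proof}
Let $\alpha\in\rH^1(U\smallsetminus\theta^{-1}(b),\bZ_\ell(1))$ be the pullback of the Kummer class of $y-b$, and let $n_i\in\bZ_\ell$ be its residue at $x_i$. For each $i$, subtract from $\alpha$ the Kummer class of $u-u(x_i)$ multiplied by $n_i$. The result is unramified at every point of $D$. The ring $\dO(D)$ is a principal ideal domain, and each of its units is a constant times an element of $1+\{h:\|h\|<1\}$. The latter group is $\ell$-divisible, so every $\mu_{\ell^n}$-torsor over $\dO(D)$ is constant. By \eqref{eq:values}, the element
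\[
v(\theta(x)-b)-\sum_i n_i\,v(u(x)-u(x_i))\in\bQ_\ell
\]
is therefore independent of $x$. Comparing two points very close to $x_i$, at different distances from it, shows that $n_i\in\bQ$.
\end{proof}

\begin{corollary}\label{cor:discs}
\leavevmode
\begin{enumerate}
\item Let $z\in U(k)$ and let $u$ be a local parameter at $z$. There are $C>0$ and $e_z\in\bQ_{>0}$ with $|\theta(x)-\theta(z)|=C|u(x)|^{e_z}$ for all $x$ near $z$.
\item If $D$ is a disc without cusps and $z,z'\in D$, then $\theta(D)$ contains every $b\in k$ with $|b-\theta(z)|<|\theta(z')-\theta(z)|$.
\item If $\theta$ is bounded on a disc $D$, and $D'\subseteq D$ is a subdisc of smaller radius, then $\osc(\theta;D')<\osc(\theta;D)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:kummer}, the function $|\theta-b|$ is constant on every disc that avoids the cusps and $\theta^{-1}(b)$. This proves (2). Applied to $b\ne\theta(z)$ close to $\theta(z)$, it shows that $\theta$ is continuous at $z$. The lemma with $b=\theta(z)$ now gives (1).

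For (3), pick $z\in D'\cap U(k)$ and apply the lemma on $D$ with $b=\theta(z)$. All exponents are non-negative, and the exponent at $z$ is positive. On the subdisc with centre $z$ and radius $s$, the oscillation is thus $C\prod_i\max(s,|u(x_i)-u(z)|)^{n_i}$. This increases strictly with $s$.
\end{proof}

\subsection{Functions with a modulus}

We extend functions on $U(k)$ additively to divisors supported on $U$. The following is Rosenlicht's notion, applied to maps of sets.

\begin{definition}
Let $\fm$ be an effective divisor supported on the cusps. A function $\vartheta\colon U(k)\to\hat k$ \textbf{has modulus} $\fm$ if $\vartheta(\dv h)=0$ for all $h\in k(X)^\times$ with $h\equiv1\bmod\fm$ and with $\dv h$ supported on $U$.
\end{definition}

\begin{recollection}[{\cite[Chapter~V]{Ser}}]\label{rec:jac}
The generalized Jacobian $J=J_\fm$ is a smooth commutative algebraic group over $k$, say of dimension $g$. Its $k$-points are the divisors of degree zero prime to $\fm$, modulo the divisors of functions $h\equiv1\bmod\fm$. The map $(x,z)\mapsto[x]-[z]$ is a morphism away from $\fm$, and a nonzero invariant differential on $J$ pulls back to a nonzero differential on $X$. Hence there are $z_1,\dots,z_g\in U(k)$ such that
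\[
U_k^g\longrightarrow J,\qquad (x_j)\longmapsto\sum_j\bigl([x_j]-[z_j]\bigr)
\]
is \'etale at $(z_j)$. Fix \'etale coordinates on $J$ at $0$, and let $\|w\|$ be the maximum norm of the coordinates of $w$. By the inverse function theorem, every $w\in J(k)$ near $0$ is the image of a tuple $(x_j)$ with $x_j$ at distance $O(\|w\|)$ from $z_j$.
\end{recollection}

In characteristic zero, moduli come from Kummer theory at $p$. There we have
\begin{equation}\label{eq:nodiv}
\{a\in L:|a-1|<1\}\cap\bigcap_n (L^\times)^{p^n}=\{1\},
\end{equation}
because a $p^n$-th root of such an $a$ is again a principal unit, which forces $a\equiv1$ modulo the $(n+1)$-st power of the maximal ideal. As $\hat k$ is divisible, the logarithm on principal units therefore extends to a homomorphism $\log\colon k^\times\to\hat k$ that kills $\bigcap_n(L^\times)^{p^n}$ for every $L$.

\begin{proposition}\label{prop:mod0}
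Let $K$ have characteristic zero, and suppose that $\theta$ omits the value $b$. Then $\log(\theta-b)$ has the sum of the cusps as a modulus.
\end{proposition}

\begin{proof}
Let $h$ be non-constant with value $1$ at all cusps. Choose $L$ such that $b$, $h$, and the zeros and poles of $h$ are defined over it. Let $\alpha\in\rH^1(U,\mu_{p^n})$ be the pullback of the Kummer class of $y-b$. Its norm along $h$ is a class on $\bP^1_L\smallsetminus\{1\}\cong\bA^1_L$, hence constant. Comparing the values at $0$ and $\infty$ and using \eqref{eq:values}, we find
\[
\prod_z(\theta(z)-b)^{\ord_z h}\in(L^\times)^{p^n}.
\]
This holds for all $n$, so the logarithm of the product vanishes.
\end{proof}

\subsection{Artin--Schreier classes}

For the rest of \S\ref{sec:jac}, let $K$ have characteristic $p$. For $f\in L[y]$, choose $F_f\in\dO(U_L)$ representing $\psi^*[f]\in\rH^1(U_L,\bZ/p)$. The class of $F_f$ is additive in $f$. By \eqref{eq:values},
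\begin{equation}\label{eq:AS}
F_f(x)-f(\theta(x))\in\wp(L')\qquad\text{for all finite $L'/L$ and all $x\in U(L')$.}
\end{equation}
By Hensel's lemma, $\wp(L)$ contains every $a\in L$ with $|a|<1$. We need a partial converse.

\begin{lemma}\label{lem:detect}
Let $G\in L(T)$, $a\in L^\times$, and let $I\subseteq(0,\infty)$ be a non-empty open interval. Suppose that $|G(T)|=|aT|>1$ for all $T\in L$ with $|T|\in I$. Then $G(T)\notin\wp(L)$ for one such $T$.
\end{lemma}

\begin{proof}
Write $L$ as the perfect closure of a discretely valued field $L_0$ that contains $a$ and the coefficients of $G$. Let $\pi$ be a uniformizer of $L_0$. Choose $T=\pi^{i/p^j}$ with $j\ge1$, $p\nmid i$ and $|T|\in I$. The valuation of $G(T)$ is negative and is not divisible by $p$ in the value group of $L_0(T)$. So $G(T)$ defines a nontrivial Artin--Schreier extension of $L_0(T)$. It stays nontrivial over the purely inseparable extension $L$.
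\end{proof}

Around each cusp $x_0$ fix a disc of radius less than $1$, with $u(x_0)=0$, that contains no other cusp. For $x\ne x_0$ in this disc and a rational number $M>1$, put
\[
D_M(x)=\{x':|u(x')-u(x)|\le|u(x)|^M\}.
\]
Let $\sw_{x_0}(f)$ be the Swan conductor of $\psi^*[f]$ at $x_0$. This is the least pole order in the class of $F_f$ in $L((u))/\wp(L((u)))$. It is zero or prime to $p$, and it does not change when $L$ grows.

\begin{lemma}\label{lem:swan}
If $\osc(f\circ\theta;D_M(x_r))<1$ for a sequence of points $x_r\in U(k)$ tending to $x_0$, then $\sw_{x_0}(f)\le M-1$.
\end{lemma}

\begin{proof}
Suppose that $m=\sw_{x_0}(f)>M-1$. Modulo $\wp(L[1/u])$ we can write $F_f=P(1/u)+H$, where $P$ is a polynomial with leading term $a_mT^m$, and $H\in L(X)$ vanishes at $x_0$. Take $r$ large, put $u_0=u(x_r)$, and enlarge $L$ to contain $u_0$. Set
\[
G(T)=P\bigl(1/(u_0(1+T))\bigr)-P(1/u_0).
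\]
We have $|H|<1$ on $D_M(x_r)$. So the hypothesis and \eqref{eq:AS} give $G(T)\in\wp(L)$ for all $T\in L$ with $|T|\le|u_0|^{M-1}$. On the other hand, since $p\nmid m$ and $u_0$ is small, $|G(T)|=|a_mu_0^{-m}T|$ for $|T|<1$. This exceeds $1$ when $|T|$ is slightly less than $|u_0|^{M-1}$, contradicting Lemma~\ref{lem:detect}.
\end{proof}

We say that a cover \textbf{splits} on a disc $D$ if, after enlarging $L$, its restriction to the affinoid $D$ is a disjoint union of copies of $D$. The cover defined by $F$ splits on $D$ as soon as $F$ differs from a constant by a function of supremum norm less than $1$. The Laurent expansion of $F_f$ at $x_0$ thus shows that, for each $f$ and all large integers $M$,
\begin{equation}\label{eq:split}
\psi^*[f]\text{ splits on }D_M(x)\text{ whenever }0<|u(x)|\le1/M.
\end{equation}
The splitting of a single class does not bound the oscillation of $\theta$, because $\psi$ might factor through the corresponding cover. The finiteness of the fibres limits how often this can happen.

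\begin{lemma}\label{lem:kernel}
Let $D$ be a disc without cusps and $x\in D$. Let $E\subseteq k$ be a finite additive subgroup whose nonzero elements have absolute value $1$, and suppose that
\[
\#E>\#\{x'\in D:\theta(x')=\theta(x)\}.
\]
If $\psi^*[cy]$ splits on $D$ for all $c\in E$, then $\osc(\theta;D)\le1$.
\end{lemma}

\begin{proof}
Write $Q(T)=\prod_{c\in E}(T-c)=\sum_{j=0}^n q_jT^{p^j}$. The $q_j$ are integral, $q_0$ is a unit, and $q_n=1$. Put
\[
P(T)=\sum_{i=0}^n q_{n-i}^{\,p^{i-n}}\,T^{p^i}.
\]
This is a separable additive polynomial of degree $\#E$ with integral coefficients and integral roots. For every $c\in k$ we have $cP(T)\equiv Q(c)^{1/p^n}T$ modulo $\wp(k[T])$. Hence the \'etale cover $P\colon\bA^1\to\bA^1$ trivializes the classes $[cy]$ with $c\in E$. These classes are pairwise distinct over $k$. Comparing degrees, we see that $P$ is the compositum of their covers.

So the pullback $\tilde U\to U$ of $P$ splits on $D$. Let $\tilde D$ be one sheet over $D$, and let $\tilde x\in\tilde D$ lie over $x$. The induced pinned morphism from $\tilde U$ to the line has a map on points $\tilde\theta$ with $P\circ\tilde\theta=\theta$. If $\osc(\theta;D)>1$, then $\osc(\tilde\theta;\tilde D)>1$. By Corollary~\ref{cor:discs}(2), the set $\tilde\theta(\tilde D)$ then contains $\tilde\theta(\tilde x)+\ker P$. This gives $\#E$ points of $D$ with value $\theta(x)$, a contradiction.
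\end{proof}

\subsection{Bounding the conductors}

We use the following condition.
\begin{itemize}
\item[$(*)$] Either the residue field of $K$ is uncountable, or there is a sequence $b_r\in k$ with $|b_r|\to\infty$ for which $\#\theta^{-1}(b_r)$ is bounded.
\end{itemize}

\begin{lemma}\label{lem:pigeon}
If $K$ is uncountable, there is $b\in K$ such that $(*)$ holds for the function $1/(\theta-b)$ on $U\smallsetminus\theta^{-1}(b)$.
\end{lemma}

\begin{proof}
We may assume that the residue field is countable. Then $K$ is a separable metric space. For some $d$, the set of $b\in K$ with $\#\theta^{-1}(b)\le d$ is uncountable. Take for $b$ a non-isolated point of this set.
\end{proof}

By Lemma~\ref{lem:kummer}, near each cusp we have $|\theta|=C|u|^{-\nu}$ for some $\nu\in\bQ$. We call the cusp a \textbf{pole} if $\nu>0$, and \textbf{bounded} otherwise.

\begin{proposition}\label{prop:poles}
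Assume $(*)$, and let $x_0$ be a pole. For every $d\ge1$ there is an integer $M$ such that $\sw_{x_0}(f)<M$ for all $f\in k[y]$ of degree at most $d$.
\end{proposition}

\begin{proof}
Fix $n>d$ prime to $p$, and a disc $\Delta$ around $x_0$ on which $|\theta|=C|u|^{-\nu}$.

\smallskip
\textit{Step 1:} Let $x\in\Delta\smallsetminus\{x_0\}$ and $M\ge2$. Since $|\theta|$ is constant on $D_{3/2}(x)$, Corollary~\ref{cor:discs}(3) gives $\osc(\theta;D_M(x))<|\theta(x)|$. As $p\nmid n$, it follows that
\begin{equation}\label{eq:power}
|\theta(x')^n-\theta(x)^n|=|\theta(x)|^{n-1}\,|\theta(x')-\theta(x)|\qquad\text{for }x'\in D_M(x).
\end{equation}
In particular, $\theta$ and $\theta^n$ have the same fibre through $x$ in $D_M(x)$.

\smallskip
\textit{Step 2:} We find $M\ge2$ and $x_r\to x_0$ such that $\osc(\theta^n;D_M(x_r))\le1$.

Suppose first that the residue field is uncountable. Let $E_M$ be the set of integral $c\in K$ for which \eqref{eq:split} holds with $f=cy^n$. The $E_M$ are $\bF_p$-subspaces whose union is the valuation ring. So one of them has infinite image in the residue field, and it contains arbitrarily large finite subgroups that inject into the residue field. For this $M$, Lemma~\ref{lem:kernel} applied to $\theta^n$ gives the bound at every $x$ close to $x_0$.

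Now suppose that $b_r$ is a sequence as in $(*)$. If $b$ is not a value of $\theta$ on $\Delta$, then $|\theta-b|$ is a monomial in $|u|$ on $\Delta$, by Lemma~\ref{lem:kummer}. It agrees with $|\theta|$ near $x_0$, hence everywhere on $\Delta$, and so $|b|\le\min_\Delta|\theta|$. Thus for large $r$ there is $x_r\in\Delta$ with $\theta(x_r)=b_r$, and necessarily $x_r\to x_0$. Choose a finite field $\bF_q\subseteq k$ with $q>\#\theta^{-1}(b_r)$ for all $r$. Choose $M$ such that \eqref{eq:split} holds for all $cy^n$ with $c\in\bF_q$. By Step~1, Lemma~\ref{lem:kernel} applies to $\theta^n$ on $D_M(x_r)$ for large $r$.

\smallskip
\textit{Step 3:} By Step~2 and \eqref{eq:power}, we have $\osc(\theta;D_M(x_r))\le|\theta(x_r)|^{1-n}$. For any $f$ of degree at most $d$ this yields
\[
\osc(f\circ\theta;D_M(x_r))\le C_f\,|\theta(x_r)|^{d-n}\longrightarrow0 .
\]
The constant $C_f$ depends on $f$, but $M$ does not. Lemma~\ref{lem:swan} concludes the proof.
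\end{proof}

The bounded cusps need a global argument, based on the residue theorem.

\begin{lemma}\label{lem:reciprocity}
Let $\fm$ be $M$ times the sum of the poles, let $f\in k[y]$, and let $\rho\ge0$. Suppose that for all $c\in k$ with $|c|\rho<1$, the conductor $\sw(cf)$ is less than $M$ at the poles and zero at the bounded cusps. Then
\[
|(f\circ\theta)(\dv h)|\le\rho
\]
whenever $h\equiv1\bmod\fm$ and $\dv h$ is supported on $U$.
\end{lemma}

\begin{proof}
Choose $L$ such that $f$, $h$, and the zeros and poles of $h$ are defined over it. Put $w=(f\circ\theta)(\dv h)\in L$, and let $c\in L$ satisfy $|c|\rho<1$. At a cusp write $F_{cf}=F'+\wp(G)$ in $L((u))$, with $F'$ of minimal pole order. By hypothesis $F'\,dh/h$ has no pole there. Moreover, $\Res(G^p\,dh/h)=\Res(G\,dh/h)^p$. So the residue of $F_{cf}\,dh/h$ at every cusp lies in $\wp(L)$. The residue theorem gives $F_{cf}(\dv h)\in\wp(L)$, and then \eqref{eq:AS} gives $cw\in\wp(L)$. If $|w|>\rho$, this contradicts Lemma~\ref{lem:detect} for the function $wT$.
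\end{proof}

\begin{proposition}\label{prop:bounded}
Assume $(*)$. Then $\sw_{x_0}(f)=0$ for every bounded cusp $x_0$ and every $f\in k[y]$.
\end{proposition}

\begin{proof}
Let $\rho(x_0)$ be the infimum of $\osc(\theta;\Delta)$ over the discs $\Delta$ around $x_0$. Let $\rho$ be the maximum of these numbers over the bounded cusps. By Lemma~\ref{lem:swan} with $M=3/2$, it suffices to prove that $\rho=0$.

Suppose that $\rho=\rho(x_0)>0$. The same lemma shows that $\sw(cy)=0$ at all bounded cusps when $|c|\rho<1$. By Proposition~\ref{prop:poles}, Lemma~\ref{lem:reciprocity} thus applies to $f=y$, with a divisor $\fm$ supported on the poles. Let $z_j\in U(k)$ be as in Recollection~\ref{rec:jac}.

The divisor $\fm$ is prime to $x_0$. So for $x,x'\ne x_0$ in a small disc $\Delta$ around $x_0$, the class $[x']-[x]$ is close to $0$ in $J_\fm$, and
\[
[x']-[x]=\sum_j\bigl([x_j]-[z_j]\bigr)+\dv h
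\]
with $h\equiv1\bmod\fm$ and $x_j$ close to $z_j$. Since $\theta$ is continuous at the $z_j$, we can choose $\Delta$ so small that always $|\theta(x_j)-\theta(z_j)|\le\rho$. Hence $\osc(\theta;\Delta)\le\rho$. By Corollary~\ref{cor:discs}(3), the oscillation on a smaller disc around $x_0$ is less than $\rho$. This contradicts the definition of $\rho(x_0)$.
\end{proof}

\begin{corollary}\label{cor:modp}
Assume $(*)$. Then $f\circ\theta$ has a modulus for every $f\in k[y]$.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:poles} and~\ref{prop:bounded}, Lemma~\ref{lem:reciprocity} applies with $\rho=0$.
\end{proof}

\section{\'Etale reconstruction for discretely valued fields}\label{sec:rec}

We now prove Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. The characteristic of $K$ is again arbitrary.

\subsection{Differentiating functions with a modulus}

We use Poizat's theorem that an infinite field interpretable in an algebraically closed field $k$ is definably isomorphic to $k$ \cite[Theorem~4.15]{Poi}. Concretely, let $Z$ be a constructible set over $k$, and let $q\colon Z\to k$ be a surjection of sets under which equality and the graphs of addition and multiplication have constructible preimages. Then $\sigma\circ q$ has constructible graph for some field automorphism $\sigma$ of $k$.

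\begin{proposition}\label{prop:diff}
Let $\vartheta_1,\vartheta_2\colon U(k)\to\hat k$ have moduli, and let $\tau\colon U(k)\to k$ be a function whose image has non-empty interior. Suppose that for every $z\in U(k)$, with local parameter $u$, there are $C_z>0$ and $e_z\in\bQ_{>0}$ such that, as $x\to z$,
\begin{align*}
|\vartheta_1(x)-\vartheta_1(z)|&=C_z|u(x)|^{e_z},\\
\vartheta_2(x)-\vartheta_2(z)&=(\tau(z)+o(1))\,(\vartheta_1(x)-\vartheta_1(z)).
\end{align*}
Then there is an automorphism $\sigma$ of $k$ such that $\sigma\circ\tau$ agrees, outside a finite set, with an element of the perfect closure of $k(X)$.
\end{proposition}

\begin{proof}
\textit{Step 1:} Choose a common modulus $\fm$ involving all cusps, and let $J$ and $z_1,\dots,z_g$ be as in Recollection~\ref{rec:jac}. The functions $\vartheta_i$ induce homomorphisms $\beta_i\colon J(k)\to\hat k$. We have $g\ge1$ because $\beta_1\ne0$. Put $e=\min_je_{z_j}$. By Recollection~\ref{rec:jac},
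\begin{equation}\label{eq:holder}
|\beta_i(w)|=O(\|w\|^e)\qquad\text{as }w\to0.
\end{equation}

\smallskip
\textit{Step 2:} Let $B$ be the $k$-vector space of bounded sequences in $\hat k$ modulo null sequences. Choose $s_r,t_r\in k^\times$ with $s_r\to0$ and $|t_r|=|s_r|^e$. For $\xi\in\Lie J$, take points $w_r\to0$ of $J(k)$ with coordinates $s_r\xi+o(s_r)$, and put
\[
\dot\beta_i(\xi)=\bigl(\beta_i(w_r)/t_r\bigr)_r\in B.
\]
Two choices of $(w_r)$ differ in $J$ by elements of norm $o(s_r)$. So by \eqref{eq:holder}, the map $\dot\beta_i\colon\Lie J\to B$ is well defined. It is additive, because the group law of $J$ is addition to first order.

Choose a nowhere vanishing vector field on an affine open $U'\subseteq U_k$ containing the $z_j$. Its image under the differential of the Abel--Jacobi map is a morphism $\xi\colon U'\to\Lie J$, and the $\xi(z_j)$ form a basis. Given $z\in U'(k)$ and $\lambda\in k$, we may compute $\dot\beta_i(\lambda\xi(z))$ with $w_r=[x_r]-[z]$, where $u(x_r)=\lambda s_r$ for a suitably normalized local parameter $u$ at $z$. This shows that
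\begin{equation}\label{eq:chain}
\dot\beta_2(\lambda\xi(z))=\tau(z)\,\dot\beta_1(\lambda\xi(z)).
\end{equation}
It also shows that $\dot\beta_1(\xi(z_j))\ne0$ when $e_{z_j}=e$.

\smallskip
\textit{Step 3:} The maps $\dot\beta_i$ are only known to be additive, so we keep track of both actions of $k$. The ring $R=k\otimes_\bZ k$ acts on additive maps $\phi\colon k\to B$ by
\[
((a\otimes b)\phi)(\lambda)=a\,\phi(b\lambda).
\]
Write $\xi(z)=\sum_j\xi_j(z)\xi(z_j)$ with $\xi_j\in\dO(U')$, and put $\phi_j(\lambda)=\dot\beta_1(\lambda\xi(z_j))$. Using \eqref{eq:chain} at $z$ and at the $z_j$, we get
\[
\sum_j\bigl(\tau(z_j)\otimes\xi_j(z)\bigr)\phi_j=\sum_j\bigl(\tau(z)\otimes\xi_j(z)\bigr)\phi_j .
\]
The $R$-module generated by the $\phi_j$ is nonzero and finitely generated, so it surjects onto a residue field $\Omega$ of $R$. Let $a_j\in\Omega$ be the image of $\phi_j$, and let $\iota,\jmath\colon k\to\Omega$ be induced by the first and second factor. Define regular functions on $U'\otimes_{k,\jmath}\Omega$ by
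\[
\omega_1=\sum_ja_j\xi_j,\qquad \omega_2=\sum_j\iota(\tau(z_j))\,a_j\xi_j .
\]
Then $\iota(\tau(z))\,\omega_1(z)=\omega_2(z)$ for all $z\in U'(k)$. Moreover $\omega_1\neq0$, since $\omega_1(z_j)=a_j$ and some $a_j$ is nonzero. Remove from $U'$ the finitely many $k$-points at which $\omega_1$ vanishes.

\smallskip
\textit{Step 4:} Let $P\in\bZ[T_1,\dots,T_n]$. After substituting $\omega_2/\omega_1$ and clearing denominators, the condition $P(\tau(x_1),\dots,\tau(x_n))=0$ becomes the vanishing of an element of $\dO(U'^n)\otimes_{k,\jmath}\Omega$. Expanding in a basis of $\Omega$ over $\jmath(k)$ shows that this condition is Zariski closed in $U'(k)^n$. Since $\tau(U'(k))$ has non-empty interior, the map
\[
q(x_1,x_2,x_3,x_4)=\frac{\tau(x_1)-\tau(x_2)}{\tau(x_3)-\tau(x_4)}
\]
is a surjection from a constructible set onto $k$, and it satisfies the hypothesis of Poizat's theorem. So $\sigma\circ q$ has constructible graph for some $\sigma$. Fixing $x_2,x_3,x_4$, we see that the same holds for $\sigma\circ\tau$ on $U'(k)$. A function with constructible graph on a curve is generically an element of the perfect closure of the function field.
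\end{proof}

\subsection{The case of curves}

\begin{lemma}\label{lem:rigid}
An isometric field automorphism $\sigma$ of $k$ that commutes with $\Gal_L$ is the identity.
\end{lemma}

\begin{proof}
The automorphism $\sigma$ preserves $L$. Since we may enlarge $L$, it suffices to show that $\sigma|_L$ is trivial.

Let $K$ have characteristic zero, and let $\sigma$ act on $\mu_{p^n}$ by the integer $\chi$. If $b^{p^n}=a\in L^\times$, then $\sigma(b)/b^\chi$ is fixed by $\Gal_L$. So $\sigma(a)/a^\chi\in(L^\times)^{p^n}$. Taking for $a$ a uniformizer gives $\chi\equiv1\bmod p^n$. Now \eqref{eq:nodiv} shows that $\sigma$ fixes all principal units, and these generate the field $L$.

Let $K$ have characteristic $p$. If $\wp(b)=a\in L$, then $\sigma(b)-b$ is fixed by $\Gal_L$. So $\sigma(a)-a\in\wp(L)$ for all $a\in L$. Take $a\in L$ with $|a|>1$ and put $a'=\sigma(a)$. Write $L$ as the perfect closure of a discretely valued field containing $a$ and $a'$, and embed the latter isometrically in $\kappa((s))$ with $\kappa$ perfect. Then
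\[
a'^n-a^n=\wp(b_n)\quad\text{with }b_n\in\kappa((s)),\qquad\text{for all }n\ge1.
\]
If $a$ and $a'$ are both $p$-th powers in $\kappa((s))$, this property passes to their $p$-th roots. So we may assume that the derivation $\partial=s\,d/ds$ does not kill both. We have $|\partial b_n|\le|b_n|\le|a|^{n/p}$. Differentiating and dividing by $na^n$, we find for $p\nmid n$ that
\[
\Bigl|\Bigl(\frac{a'}{a}\Bigr)^n\frac{\partial a'}{a'}-\frac{\partial a}{a}\Bigr|\le|a|^{-n(1-1/p)}\longrightarrow0 .
\]
As $|a'/a|=1$, both logarithmic derivatives are nonzero, and $(a'/a)^n$ converges along the integers prime to $p$. Comparing $n$ and $n+p$ gives $(a'/a)^p=1$, so $a'=a$. The elements with $|a|>1$ generate $L$.
\end{proof}

\begin{proposition}\label{prop:curves}
Let $\theta$ be as in \S\ref{sec:jac}. If $K$ has characteristic $p$, assume that $K$ is uncountable or that the fibres of $\theta$ have bounded cardinality. Then $\theta$ is regular.
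\end{proposition}

\begin{proof}
Since $\theta$ is continuous, it suffices to show that it agrees outside a finite set with an element of the perfect closure of $k(X)$. We may therefore shrink $U$ and apply fractional linear transformations to $\theta$.

In characteristic zero, arrange that $\theta$ omits $0$ and $1$, and put
\[
(\vartheta_1,\vartheta_2,\tau)=\bigl(\log\theta,\ \log(\theta-1),\ \theta/(\theta-1)\bigr).
\]
In characteristic $p$, arrange $(*)$, using Lemma~\ref{lem:pigeon} if necessary, and put
\[
(\vartheta_1,\vartheta_2,\tau)=(\theta,\ \theta^{p+1},\ \theta^p).
\]
The $\vartheta_i$ have moduli by Proposition~\ref{prop:mod0} and Corollary~\ref{cor:modp}. The other hypotheses of Proposition~\ref{prop:diff} follow from Corollary~\ref{cor:discs}. Hence $\theta=\sigma\circ g$ outside a finite set, for some automorphism $\sigma$ of $k$ and some non-constant $g$ in the perfect closure of $k(X)$.

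Enlarge $L$ so that $g$ is defined over it. Both $\theta$ and $g$ are $\Gal_L$-equivariant, and $g$ takes all but finitely many values. So $\sigma$ commutes with $\Gal_L$. At a general point $z$, the function $g-g(z)$ takes all small values near $z$, and its absolute value is a monomial in $|u|$. Comparison with Corollary~\ref{cor:discs}(1) gives $|\sigma(a)|=C|a|^\mu$ for all small $a$, with $\mu\in\bQ_{>0}$. By multiplicativity, $|\sigma(a)|=|a|^\mu$ for all $a$.

Since $\sigma(L)=L$, multiplication by $\mu$ is an automorphism of $v(L^\times)$. Thus $\mu=1$ in characteristic zero, and $\mu\in p^\bZ$ in characteristic $p$. Moving a power of Frobenius from $\sigma$ to $g$, we may assume that $\mu=1$. Then $\sigma$ is the identity by Lemma~\ref{lem:rigid}.
\end{proof}

\subsection{Arbitrary dimension}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Recollections~\ref{rec:points} and~\ref{rec:reduction}, we must show that the map on points $\theta$ of a pinned morphism $\psi\colon X_\et\to\bA^1_{K,\et}$ is regular, for every $X$ of finite type. Regularity is local for the $h$-topology. The loci $\theta\ne0$ and $\theta\ne1$ are open and cover $X$, so after a translation we may assume that $\theta$ omits $0$. By de Jong's theorem \cite{dJ} and a finite extension of $K$, we may also assume that $X_k$ is open in a smooth connected projective variety.

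Let $\alpha\in\rH^1(X_k,\bQ_\ell(1))$ be the pullback of the Kummer class of $y$. Let $C\to X_k$ be a morphism from a smooth connected affine curve. It is defined over a finite extension of $K$. By Proposition~\ref{prop:curves} and Recollection~\ref{rec:reduction}, the restriction of $\psi$ to $C$ is induced by a unit $g_C$ on $C^\awn$. In particular, $\alpha|_C$ is the Kummer class of $g_C$.

Let $X_k\to A$ be the semi-abelian Albanese map. It induces an isomorphism on $\rH^1(-,\bQ_\ell)$, see \cite{SS}, so $\alpha$ is a linear form on the rational Tate module $V_\ell A$. Any two points of $X_k$ lie on an irreducible curve. Hence there are finitely many curves $C_i$ as above such that the product $A'$ of their semi-abelian Albanese varieties surjects onto $A$. A common power of the units $g_{C_i}$ defines a character $\chi$ of $A'$, and $V_\ell\chi$ is a positive integer multiple of the pullback of $\alpha$. So $\chi$ is trivial on the reduced identity component of $\ker(A'\to A)$, and a power of $\chi$ descends to $A$. We obtain $g\in\dO(X_k)^\times$ with Kummer class $N\alpha$, for some $N\ge1$.

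On every curve $C$, the unit $g_C^N/g$ has trivial class in $\rH^1(C,\bQ_\ell(1))$, and is therefore constant. After scaling $g$, we thus have $\theta^N=g$ on $X(k)$. Let $X'\to X_k$ be a finite surjection from an integral variety on which $g$ has an $N$-th root $g'$. The function $\theta/g'$ on $X'(k)$ takes finitely many values and is regular on every curve, so it is constant. Hence $\theta$ is regular on $X'$, and so on $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
A complete discretely valued field is uncountable, so one implication follows from Theorem~\ref{thm:A}. If the residue field $\kappa$ has characteristic zero, then $K\cong\kappa((t))$, and $k$ is the union of the fields $\kappa'((t^{1/n}))$ with $\kappa'/\kappa$ finite. The substitutions
\[
t^{1/n}\longmapsto t^{1/n}(1+t)^{1/n},
\]
taken with the binomial series, define an automorphism $\sigma$ of $k$ that commutes with $\Gal_K$. Therefore $\sigma|_K$ induces an autoequivalence of $\Spec(K)_\et$ isomorphic to the identity. Applying $\sigma$ to coefficients then gives a pinned autoequivalence of $\bA^1_{K,\et}$ over $\Spec(K)_\et$. It fixes the closed points $y=a$ for $a\in\bQ$ and moves the point $y=t$. No polynomial does this.
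\end{proof}

\section{\'Etale reconstruction over general base schemes}

To prove Theorem~\ref{thm:D}, we spread out from the generic fibre, as in \cite[\S6]{CS}. We use Kummer covers in place of quasi-sections, which is why no openness condition appears.

\begin{proposition}\label{prop:spread}
Let $S$ be an integral noetherian scheme with function field $K$. Let $X$ and $Y$ be of finite type over $S$, with $X$ normal, integral and dominant over $S$. Let $\ph\colon X_\et\to Y_\et$ be a geometric morphism over $S_\et$ whose generic fibre is induced by a $K$-morphism $g_K\colon X_K^\awn\to Y_K$. Then $\ph$ is induced by an $S$-morphism $g\colon X^\awn\to Y$.
\end{proposition}

\begin{proof}
Here $X^\awn$ is $X$ if $K$ has characteristic zero, and the perfection of $X$ otherwise. Let $V\to Y$ be \'etale with $V$ affine. Then $W=\ph^*V$ is a separated quasi-compact \'etale $X$-scheme \cite[Theorem~A.8, Corollary~A.9]{CHW}. The hypothesis gives morphisms $g_{V,K}\colon W_K^\awn\to V_K$, natural in $V$.

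\smallskip
\textit{Step 1:} We extend $g_{V,K}$ to $W^\awn$. Since $W$ is normal, we must show that $w(g_{V,K}^*a)\ge0$ for every $a\in\dO(V)$ and the valuation $w$ of every point $x\in W$ of codimension one. One of $a$ and $1+a$ is a unit at $\ph(x)$. After shrinking $V$, we may thus assume that $a$ and some prime $l$ are invertible on $V$. The \'etale cover $V[a^{1/l^n}]$ pulls back to an \'etale cover of $W$, whose generic fibre extracts an $l^n$-th root of $g_{V,K}^*a$. So $w(g_{V,K}^*a)$ is divisible by every power of $l$ in the value group. That group is $\bZ$ or $\bZ[1/p]$ with $p\ne l$, and therefore $w(g_{V,K}^*a)=0$.

\smallskip
\textit{Step 2:} The extensions are natural in $V$ by density. They give an $S$-morphism $g\colon X^\awn\to Y$ and natural maps $\gamma_V\colon\ph^*V\to g^*V$. These are compatible with the structure over $S_\et$, as can be checked on the generic fibre. Each $\gamma_V$ is separated, \'etale and birational, hence an open immersion.

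Taking for $V$ the affine opens of $Y$, we see that $\ph(x)$ is a specialization of $g(x)$ for every $x\in X$. Suppose that $x$ is closed in its fibre over $S$. Then so is $g(x)$, and $\ph(x)$ lies in the same fibre. Hence $\ph(x)=g(x)$, and the geometric fibres of $\ph^*V$ and $g^*V$ over $x$ have the same cardinality. So the closed complement of the image of $\gamma_V$ contains no point that is closed in its fibre over $S$. It is therefore empty, and $\gamma$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The comparison map is injective for every source of finite type over $S$, by \cite[Lemma~5.4]{CS} applied to the reduced schemes that map to the source by a finite universal homeomorphism. For surjectivity, let $\ph$ be chivalrous. The normalization $\nu\colon X^\nu\to X$ is finite because $S$ is Nagata, and each component of $X^\nu$ dominates $S$. The generic fibre of $\ph\circ\nu_\et$ is pinned \cite[Remark~2.1]{CS}, hence algebraic by assumption. By Proposition~\ref{prop:spread}, the morphism $\ph\circ\nu_\et$ is induced by some $g'\colon(X^\nu)^\awn\to Y$.

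By injectivity, the two pullbacks of $g'$ to $(X^\nu\times_XX^\nu)^\awn$ agree. Both sides of the comparison map satisfy descent along the $h$-covering $\nu$, by \cite[Theorem~5.1, Corollary~5.9]{CHW}; compare the proof of \cite[Lemma~6.14]{CS}. So $g'$ descends to $g\colon X^\awn\to Y$, and $g_\et\cong\ph$.
\end{proof}

\begin{thebibliography}{CHW}

\bibitem[Ber]{Ber} Z.~Berens, \emph{\'Etale reconstruction for $\bF_p(t)$-schemes}, arXiv:2509.23485.

\bibitem[CHW]{CHW} M.~Carlson, P.~J.~Haine and S.~Wolf, \emph{Reconstruction of schemes from their \'etale topoi}, arXiv:2407.19920.

\bibitem[CS]{CS} M.~Carlson and J.~Stix, \emph{The \'etale topos reconstructs varieties over sub-$p$-adic fields}, arXiv:2410.22474.

\bibitem[CDH]{CDH} B.~Castle, I.~Dan-Cohen and A.~Hasson, \emph{A curve and its abstract generalized Jacobian}, arXiv:2605.09155.

\bibitem[CV]{CV} B.~Creutz and J.~F.~Voloch, \emph{The Brauer--Manin obstruction for constant curves over global function fields}, Ann. Inst. Fourier \textbf{72} (2022).

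\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Gro]{Gro} A.~Grothendieck, \emph{Brief an G.~Faltings}, in: Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. \textbf{242}, Cambridge Univ. Press, 1997, 49--58.

\bibitem[Lep]{Lep} E.~Lepage, \emph{Tempered fundamental group and metric graph of a Mumford curve}, Publ. Res. Inst. Math. Sci. \textbf{46} (2010), 849--897.

\bibitem[Moc]{Moc} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. \textbf{138} (1999), 319--423.

\bibitem[Poi]{Poi} B.~Poizat, \emph{Stable groups}, Math. Surveys Monogr. \textbf{87}, Amer. Math. Soc., 2001.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Algebraic groups and class fields}, Grad. Texts in Math. \textbf{117}, Springer, 1988.

\bibitem[SS]{SS} M.~Spie\ss{} and T.~Szamuely, \emph{On the Albanese map for smooth quasi-projective varieties}, Math. Ann. \textbf{325} (2003), 1--17.

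\bibitem[Voe]{Voe} V.~A.~Voevodsky, \emph{\'Etale topologies of schemes over fields of finite type over $\bQ$}, Math. USSR-Izv. \textbf{37} (1991), 511--523.

\bibitem[Zil]{Zil} B.~Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. IMRN (2014), no.~5, 1425--1439.

\end{thebibliography}

\end{document}
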